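# Only Two Patterns Prevent a Reduction to Equality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the communication problems that can be solved with a constant number of Equality queries. They are exactly the problems that avoid two patterns: large Greater-Than matrices, and slightly noisy copies of $C_4$-free graphs of large minimum degree (or their complements). It follows that $\mathsf{SMAR}\cap\mathsf{coSMAR}=\Gamma_2=\mathsf P^{\mathsf{EQ}}$. This answers a question of Göös, Harms, Imbach, and Sokolov, and includes the recent characterization of idempotent Schur multipliers as a special case. It also follows that the problems reducing to Equality are the only total problems with constant zero-error information complexity, and the only ones for which $k$ instances can be solved with $o(k\log k)$ bits.

## 1 Introduction

Alice holds a row $x$ and Bob holds a column $y$ of a boolean matrix $M$, and they want to learn $M(x,y)$. An Equality query tells them whether $a(x)=b(y)$, for functions $a,b$ of their choice. Write $\mathsf D^{\mathsf{EQ}}(M)$ for the number of adaptive queries they need. A *problem* $\mathcal P$ is a family of finite, total boolean matrices. It *reduces to Equality*, written $\mathcal P\in\mathsf P^{\mathsf{EQ}}$, if $\mathsf D^{\mathsf{EQ}}$ is bounded on $\mathcal P$. As in [GHIS25], all our complexity classes are constant-cost classes.

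Two kinds of matrices are known to need many queries. The first is the $t\times t$ Greater-Than matrix $\mathsf{GT}_t(i,j)=\mathbb 1[i\ge j]$. The second is the incidence matrix of a rich system of points and lines.

> **Definition 1.1.** A *$d$-pseudoplane* is a nonempty boolean matrix $G$ with at least $d$ ones in every row and column, and no $2\times2$ all-ones submatrix. A matrix $M$ *imitates* this $d$-pseudoplane if there are distributions $\alpha_u$ on the rows of $M$ and $\beta_v$ on its columns such that
> $$\forall u,v:\qquad \Pr_{(x,y)\sim\alpha_u\times\beta_v}\big[M(x,y)\ne G(u,v)\big]\le 1/d .$$
> We call $M$ *$d$-free* if neither $M$ nor $\neg M$ imitates any $d$-pseudoplane.

Containing $G$ as a submatrix is the case where all the distributions are point masses. Our main theorem says that there is no third kind of hard matrix.

> **Theorem 1.2.** A problem $\mathcal P$ reduces to Equality if and only if there are constants $t,d$ such that every $M\in\mathcal P$ is $d$-free and has no $\mathsf{GT}_t$ submatrix.

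**Applications.** To show that some property forces a reduction to Equality, it now suffices to check that the property rules out both patterns. We do this for several well-known properties of Equality, defined in Section 1.1, and find that each one characterizes $\mathsf P^{\mathsf{EQ}}$.

> **Theorem 1.3.** For every problem $\mathcal P$, the following are equivalent.
> 1. $\mathcal P$ reduces to Equality.
> 2. $\mathcal P$ has constant $\gamma_2$-norm.
> 3. Both $\mathcal P$ and $\neg\mathcal P$ have constant support margin.
> 4. The $\varepsilon$-approximate $\gamma_2$-norm of $\mathcal P$ is $o(\log(1/\varepsilon))$ as $\varepsilon\to0$.
> 5. $\mathcal P$ has constant zero-error information complexity.
> 6. Solving $k$ instances of $\mathcal P$ takes $o(k\log k)$ bits of randomized communication.

The equivalence of (1) and (2) is due to Beke, Goh, Hatami, Jaffe, and Naylor [BGHJN26]. To our knowledge, the implications from each of (3)–(6) to (1) are new.

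Section 2 develops our technique, Section 3 builds the protocol for Theorem 1.2, and Section 4 proves the lower bounds that complete both theorems. Section 5 lists open problems.

### 1.1 Context and Consequences for Constant-Cost Communication

**Support margin and the $\gamma_2$-norm.** For a real matrix $B$, the norm $\gamma_2(B)$ is the least $g$ such that $B(x,y)=\langle f(x),h(y)\rangle$ for vectors satisfying $\|f(x)\|\,\|h(y)\|\le g$ for all $x,y$. The class $\Gamma_2$ consists of the problems with bounded $\gamma_2$-norm.

Hambardzumyan, Hatami, and Hatami [HHH23] proved $\mathsf P^{\mathsf{EQ}}\subseteq\Gamma_2$ and conjectured the converse, which is equivalent to a question of Katavolos and Paulsen on idempotent Schur multipliers. The conjecture was proved for $C_4$-free matrices [Tom25], then with a polylogarithmic dependence on the matrix size [GH25], and finally in full [BGHJN26].

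Göös, Harms, Imbach, and Sokolov [GHIS25] introduced a weaker condition. A problem has constant *support margin*, written $\mathcal P\in\mathsf{SMAR}$, if for some $\gamma>0$ the rows and columns of each $M\in\mathcal P$ can be assigned unit vectors whose inner products are $0$ on the zeros of $M$ and exceed $\gamma$ in absolute value on the ones. They proved $\Gamma_2\subseteq\mathsf{SMAR}\cap\mathsf{coSMAR}$ and asked about the converse.

> **Question 1.4** ([GHIS25]). Is $\mathsf{SMAR}\cap\mathsf{coSMAR}=\Gamma_2$?

The difficulty is that the witnesses are not integer-valued. Witnesses $A$ for $M$ and $B$ for $\neg M$ give $M=A^2/(A^2+B^2)$ entrywise, but entrywise division does not preserve bounded $\gamma_2$-norm. Theorem 1.3 answers the question positively.

We also obtain a gap for the approximate norm
$$\gamma_2^\varepsilon(\mathcal P)=\sup_{M\in\mathcal P}\ \min\{\gamma_2(B):\|B-M\|_\infty\le\varepsilon\}.$$
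Either it is bounded independently of $\varepsilon$, or it is at least $\log_3(1/\varepsilon)-5$ for all $\varepsilon\le1/3$. Méla [Mél82] found this logarithmic threshold for measures on abelian groups, and his construction shows that 1-Hamming Distance attains $O(\log(1/\varepsilon))$.

**Information complexity.** Let $\Pi$ denote the transcript of a protocol, including its public coins. Its information cost on inputs $(x,y)\sim\mu$ is
$$\mathrm{IC}_\mu(\Pi)=I(\Pi;x\mid y)+I(\Pi;y\mid x).$$
The *zero-error information complexity* of $\mathcal P$ is $\sup_{M,\mu}\inf_\Pi \mathrm{IC}_\mu(\Pi)$, where $\Pi$ must always be correct on every entry of $M$. Braverman [Bra15] showed that this is constant for Equality, even though zero-error protocols for $n$-bit Equality need $\Omega(n)$ bits. By Theorem 1.3, his example accounts for every total problem with this property.

**Direct sums.** Let $\mathrm R(\mathcal P^k)$ be the public-coin cost of computing $k$ entries of a matrix $M$, all correct with probability $2/3$, maximized over $M\in\mathcal P$. If one instance has constant cost, then majority voting gives $\mathrm R(\mathcal P^k)=O(k\log k)$.

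Feder, Kushilevitz, Naor, and Nisan [FKNN95] removed the logarithm for Equality. It cannot be removed for certain other problems [BB19], including 1-Hamming Distance [Sağ18, HR24]. We settle this for all problems of constant randomized cost: those in $\mathsf P^{\mathsf{EQ}}$ cost $O(k)$, and *all the others* cost $\Theta(k\log k)$.

**Related structure theorems.** Cheung, Hatami, Zhao, and Zilberstein [CHZZ24] used additive combinatorics to characterize $\Gamma_2$ among the XOR functions of constant randomized cost. Theorem 1.2 assumes neither a group structure nor a protocol.

Our statement is inspired by a classical fact of model theory: a stable theory is weakly normal exactly when it has no type-definable pseudoplane [Pil96, Chapter 4]. That fact does not transfer directly to finite matrices. For example, forests reduce to Equality, yet their limits include infinitely branching trees, which are pseudoplanes.

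## 2 Technique: Centers of Clusters

We build a protocol for $M$ out of protocols for two simpler matrices, whose rows or columns are majority votes of those of $M$.

> **Definition 2.1 (Clusters and Centers).** Let $M$ have distinct rows and let $0<\varepsilon\le1/4$. A set $I$ of at least $4$ rows is an *$\varepsilon$-cluster* if every column takes a single value on at least a $1-\varepsilon$ fraction of $I$. Its *center* $e_I$ is the row vector of these majority values. The *row-center matrix* has the same columns as $M$ and one row $e_I$ for each $\varepsilon$-cluster $I$. Column clusters and the *column-center matrix* are defined by transposing.

For example, in 1-Hamming Distance on long strings, the neighbors of a string $y$ form a cluster whose center is the indicator of $y$. Clusters are the "good sets" of Malliaris and Shelah [MS14], and similar sets are used in [GH25].

**Why centers?** Three properties make an induction possible.

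- (Section 2.1): Every large set of rows contains a cluster, and passing to centers lowers the Littlestone dimension.
- (Section 2.2): An Equality protocol for the centers lets Bob name a few column centers that stand in for his column.
- (Section 2.3): Once these stand-ins have disposed of the large all-ones rectangles, what remains is sparse and easy.

In all our protocols the players may send bits, at the price of one query per bit. In particular, it suffices that one player learns the answer.

### 2.1 From Greater-Than to Clusters via Littlestone Dimension

Consider a complete binary decision tree whose inner nodes are labelled by columns. Each row follows a root-to-leaf path determined by its entries. A set of rows *shatters* the tree if every path is followed by some row. The *Littlestone dimension* $\mathrm{Ldim}$ of the set is the largest depth of a tree it shatters, and is $-1$ for the empty set. Put
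$$\ell(M)=\mathrm{Ldim}(M)+\mathrm{Ldim}(M^{\mathsf T}).$$
We use two standard facts.

- **(L1)** Any column splits a nonempty set of rows into two parts, one of which has smaller Littlestone dimension than the whole set. Otherwise we could build a deeper shattered tree with that column at the root.
- **(L2)** If $M$ has no $\mathsf{GT}_t$ submatrix, then $\ell(M)\le2^{O(t)}$. This is due to Shelah and Hodges; see [ALMM19].

Taking submatrices, negating, and transposing preserve $d$-freeness and do not increase $\ell$. Also, a $d$-free matrix is $d'$-free for all $d'\ge d$.

> **Lemma 2.2.** Let $M$ have distinct rows and $\ell(M)\le\ell$. Every set $A$ of at least $4\varepsilon^{-\ell}$ rows contains an $\varepsilon$-cluster of size at least $\varepsilon^\ell|A|$.

*Proof.* As long as some column splits the current set into two parts, each holding more than an $\varepsilon$ fraction, move to a part of smaller Littlestone dimension, using (L1). This happens at most $\ell$ times. ∎

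> **Lemma 2.3.** Let $M$ be $d$-free, with distinct rows and $\ell(M)\le\ell$. Let $\varepsilon\le\min(1/(2d),\,2^{-\ell-2})$. If the row-center matrix $M'$ is nonempty, then it is $2d$-free and $\ell(M')\le\ell-1$.

*Proof.* Suppose $M'$ or $\neg M'$ imitates a $2d$-pseudoplane. Replace each sampled center $e_I$ by a uniformly random row of $I$. The error on each entry grows by at most $\varepsilon$, so it is at most $1/d$. This contradicts $d$-freeness.

Next let $h=\mathrm{Ldim}(M)$, and suppose the centers shatter a tree of depth $h$. If $e_I$ follows a path, then so do at least $(1-h\varepsilon)|I|\ge2$ rows of $I$. Two such rows differ in some column, which we place at the end of the path. Doing this for every path gives a tree of depth $h+1$ shattered by $M$, a contradiction. Hence $\mathrm{Ldim}(M')\le h-1$.

Finally let $h'=\mathrm{Ldim}(M^{\mathsf T})$, and suppose some $2^{h'+1}$ columns shatter a tree of depth $h'+1$ labelled by centers. Since $2^{h'+1}\varepsilon<1$, each label $e_I$ agrees with some row of $I$ on all these columns. Replacing the labels by such rows contradicts the definition of $h'$. Hence $\mathrm{Ldim}(M'^{\mathsf T})\le h'$. ∎

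Both lemmas hold for columns by symmetry.

### 2.2 From Protocols to Sunflowers via Labels

An *$r$-labelling* of $M$ assigns a set $\Lambda(\cdot)$ of at most $r$ labels to each row and each column, so that
$$M(x,y)=\varphi_x\big(\Lambda(x)\cap\Lambda(y)\big)$$
for some functions $\varphi_x$.

If $\mathsf D^{\mathsf{EQ}}(M)\le q$, then $M$ has a $2^q$-labelling. Indeed, for each node $v$ of the protocol tree, with query "$a_v(x)=b_v(y)$?", give $x$ the label $(v,a_v(x))$ and give $y$ the label $(v,b_v(y))$.

A list of sets is a *sunflower with kernel $w$* if every two of them intersect in exactly $w$. The sunflower lemma [ER60] says that for all $r,p$ there is an $s\ge p$ such that every list of $s$ sets of size at most $r$, repetitions allowed, contains a sunflower with $p$ members.

> **Lemma 2.4.** Let $\Lambda$ be an $r$-labelling of $M$, and let $J$ be a set of columns whose label sets form a sunflower with kernel $w$. Every row $x$ takes the value $\varphi_x(\Lambda(x)\cap w)$ on all but at most $r$ columns of $J$.

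*Proof.* The sets $\Lambda(y)\setminus w$ for $y\in J$ are disjoint, so $\Lambda(x)$ meets at most $r$ of them. For every other $y\in J$ we have $\Lambda(x)\cap\Lambda(y)=\Lambda(x)\cap w$. ∎

We also need a standard fact about representative families [Mon85].

> **Lemma 2.5.** Every family $\mathcal F$ of sets of size at most $r$ has a subfamily $\mathcal R$ of size at most $(r+1)^j$ with this property: if a set $T$ of size at most $j$ is disjoint from some member of $\mathcal F$, then it is disjoint from some member of $\mathcal R$.

*Proof.* We may assume $\mathcal F\neq\emptyset$. Pick $F\in\mathcal F$. For $j=0$ take $\mathcal R=\{F\}$. For $j\ge1$, also include, for each $u\in F$, the subfamily given by induction with parameter $j-1$ for the members of $\mathcal F$ that avoid $u$. The total size is at most $1+r(r+1)^{j-1}\le(r+1)^j$.

If $T$ misses $F$, we are done. Otherwise pick $u\in T\cap F$ and apply the inductive guarantee to $T\setminus\{u\}$. ∎

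### 2.3 From Sparse Matrices to Protocols via Random Rectangles

We view matrices as bipartite graphs. Pseudoplanes enter the argument through the following theorem.

> **Theorem 2.6** (McCarty [McC21]). For every $k$, every bipartite graph of sufficiently large average degree contains either $K_{k,k}$ or an induced $C_4$-free subgraph of average degree at least $k$.

A graph of average degree at least $2d$ has an induced subgraph of minimum degree at least $d$. So there is a number $D=D(s,d)$ with the following property:

$(*)$ *If $M$ is $d$-free, then every $K_{s,s}$-free submatrix of $M$ with $n$ vertices has at most $Dn$ edges.*

We need this even when the copies of $K_{s,s}$ are destroyed by deleting edges, provided that an Equality protocol decides which edges to delete.

> **Lemma 2.7.** Let $M$ be $d$-free, let $U$ have an $r$-labelling, and suppose $G=M\wedge\neg U$ is $K_{s,s}$-free. Then $\mathsf D^{\mathsf{EQ}}(G)$ is bounded by a function of $d,r,s$.

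*Proof.* Let $(\Lambda,\varphi)$ be the labelling of $U$, and consider any submatrix of $G$, with $n$ vertices and $m$ edges. Colour each label red or blue at random. Independently, give each row $x$ a uniformly random subset $z_x\subseteq\Lambda(x)$ and each column $y$ a uniformly random subset $z_y\subseteq\Lambda(y)$. For each set $z$ of labels, define within the submatrix
$$A_z=\{x: z_x=z,\ \Lambda(x)\setminus z\text{ is all red},\ \varphi_x(z)=0\},$$
$$B_z=\{y: z_y=z,\ \Lambda(y)\setminus z\text{ is all blue}\}.$$

On $A_z\times B_z$ we have $\Lambda(x)\cap\Lambda(y)=z$, so $U=0$ and $G=M$ there. Each rectangle $A_z\times B_z$ is therefore a $K_{s,s}$-free submatrix of $M$. The rectangles are vertex-disjoint, so by $(*)$ they contain at most $Dn$ edges in total.

On the other hand, fix an edge $(x,y)$ of the submatrix and let $z=\Lambda(x)\cap\Lambda(y)$. Then $\varphi_x(z)=0$, and the sets $\Lambda(x)\setminus z$ and $\Lambda(y)\setminus z$ are disjoint. So the edge lies in $A_z\times B_z$ with probability at least $4^{-r}\cdot4^{-r}$. Taking expectations gives $m\le16^rDn$.

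Thus every submatrix of $G$ has a vertex of degree at most $\Delta=2\cdot16^rD$. Remove such vertices one at a time, and let each record its neighbors at the time of removal. Then $G(x,y)=1$ exactly when one of $x,y$ has recorded the other. This can be tested with $2\Delta$ queries. ∎

## 3 Pattern-Free Matrices Reduce to Equality

By (L2), the next theorem gives the "if" direction of Theorem 1.2.

> **Theorem 3.1.** For all $\ell,d$ there is a number $q(\ell,d)$ such that every $d$-free matrix $M$ with $\ell(M)\le\ell$ has $\mathsf D^{\mathsf{EQ}}(M)\le q(\ell,d)$.

We use induction on $\ell$, for all $d$ simultaneously. If $\ell=0$, then $M$ is constant. So let $\ell\ge1$, assume the theorem for $\ell-1$, and call a quantity *bounded* if it is bounded by a function of $\ell$ and $d$. The inductive step rests on the following lemma.

> **Lemma 3.2 (Common Column).** Let $N$ be $d$-free, with distinct rows, distinct columns, and $\ell(N)\le\ell$. There is an Equality protocol of bounded cost which, on input $(x,y)$, either computes $N(x,y)$, or ends with both players knowing the same column $y^*$ with $N(x,y^*)=1$.

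*Proof of Theorem 3.1 from Lemma 3.2.* By (L1), each column $y$ has a bit $b(y)$ such that the rows $\{x:M(x,y)=b(y)\}$ have smaller Littlestone dimension than $M$. Bob announces $b=b(y)$. Let $N$ be the restriction of $M$ to the columns with this bit, negated if $b=0$, with duplicate rows and columns merged.

The players run Lemma 3.2 on $N$. If it does not give the answer, then they both know $y^*$, and their input lies in the submatrix of $N$ with rows $\{x':N(x',y^*)=1\}$. This submatrix is $d$-free, and its $\ell$-value is at most $\ell-1$ by the choice of $b$. They finish with the protocol given by the inductive hypothesis. ∎

### 3.1 Proof of Lemma 3.2

Set $\varepsilon=\min(1/(2d),2^{-\ell-2})$. Let $N'$ be the row-center matrix of $N$, and $N''$ its column-center matrix. By Lemma 2.3 and the inductive hypothesis, both have protocols of cost $q_0=q(\ell-1,2d)$.

Put $r=2^{q_0}$, and fix $r$-labellings $(\Lambda',\varphi')$ of $N'$ and $(\Lambda'',\varphi'')$ of $N''$. If either matrix is empty, use empty label sets for it. Note that $\Lambda'$ labels the columns of $N$, while $\Lambda''$ labels its rows.

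**Bob's stand-ins.** Let $p=\lceil4r\varepsilon^{-\ell}\rceil$, and let $s$ be given by the sunflower lemma for $r$ and $p$. Call a set $w$ of labels *popular* if there is a column cluster $J$ with $4r\le|J|\le p$ whose sets $\Lambda'(y)$ form a sunflower with kernel $w$.

For each popular $w$, fix one such cluster $J_w$ in advance, and let $c_w$ be its center. Thus $c_w$ is a column of $N''$, and $c_w(x)$ is the majority value of row $x$ on $J_w$. Define
$$U(x,y)=\bigvee_{\text{popular }w\,\subseteq\,\Lambda'(y)}c_w(x).$$
Bob can list the at most $2^r$ centers in this disjunction. So the players can compute $U$ at bounded cost by running the protocol for $N''$ on each of them.

**Claim 3.3.** *The matrix $N\wedge\neg U$ is $K_{s,s}$-free.*

*Proof.* Suppose $N=1$ and $U=0$ on $A\times B$, where $|A|=|B|=s$. By Lemma 2.2, $A$ contains a row cluster $I$. Its center $e=e_I$ equals $1$ on all of $B$.

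The set $B$ contains $p$ columns whose $\Lambda'$-sets form a sunflower, with kernel $w$ say. By Lemma 2.2 for columns, these include a cluster $J$ of size at least $4r$. So $w$ is popular, and $w\subseteq\Lambda'(y)$ for all $y\in J$.

We apply Lemma 2.4 twice to the row $e$ of $N'$. First, $e=1$ on $J$ and $|J|>r$, so $\varphi'_e(\Lambda'(e)\cap w)=1$. Second, $J_w$ is a sunflower with the same kernel, so $e=1$ on all but $r$ columns of $J_w$. These make up at least $3/4$ of $J_w$.

The density of ones of $N$ on $I\times J_w$ is therefore at least $\frac34(1-\varepsilon)>\frac12$. Hence some $x\in I$ has $c_w(x)=1$. But then $U(x,y)=1$ for every $y\in J$, a contradiction. ∎

**The protocol.** The players first compute $U(x,y)$.

*Case 1: $U(x,y)=0$.* Then $N(x,y)=(N\wedge\neg U)(x,y)$. The matrix $U$ has a protocol of bounded cost, and hence a labelling of bounded size. By Claim 3.3 and Lemma 2.7, the players can compute this value at bounded cost.

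*Case 2: $U(x,y)=1$.* Then Bob has found a popular $w$ with $c_w(x)=1$. He cannot afford to send $w$, so the players agree on a substitute. By comparing their labels in pairs, using $r^2$ queries, they both learn
$$z=\Lambda''(x)\cap\Lambda''(c_w).$$
Consider the sets $\Lambda''(c_{w'})\setminus z$, where $w'$ ranges over the popular sets with $z\subseteq\Lambda''(c_{w'})$. Apply Lemma 2.5 with $j=r$, and let $\mathcal R_z$ be the resulting list of at most $(r+1)^r$ indices $w'$. The list depends only on $z$, so both players know it.

The set $\Lambda''(x)$ is disjoint from $\Lambda''(c_w)\setminus z$. It is therefore disjoint from $\Lambda''(c_{w^*})\setminus z$ for some $w^*\in\mathcal R_z$. This means $\Lambda''(x)\cap\Lambda''(c_{w^*})=z$, and so
$$c_{w^*}(x)=\varphi''_x(z)=c_w(x)=1 .$$
In particular, $N(x,y^*)=1$ for some $y^*\in J_{w^*}$. Alice finds such a pair $(w^*,y^*)$ by herself, and sends the position of $w^*$ in $\mathcal R_z$ and of $y^*$ in $J_{w^*}$. There are at most $(r+1)^rp$ possibilities, so the cost is bounded. ∎

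## 4 Margin, Information, and Direct Sums

Say that $\mathcal P$ *has Greater-Than* if every $\mathsf{GT}_t$ is a submatrix of some $M\in\mathcal P$. Say that it *has pseudoplanes* if for every $d$ some $M\in\mathcal P$ imitates a $d$-pseudoplane. The condition in Theorem 1.2 fails exactly when
$$\mathcal P\text{ has Greater-Than, or }\mathcal P\text{ has pseudoplanes, or }\neg\mathcal P\text{ has pseudoplanes.}\tag{†}$$
By Section 3, every $\mathcal P\notin\mathsf P^{\mathsf{EQ}}$ satisfies (†).

In this section we show that item (1) of Theorem 1.3 implies each of (2)–(6), and that (†) contradicts each of them. This proves Theorem 1.3 and the "only if" direction of Theorem 1.2.

The first case of (†) is already understood. As $t\to\infty$, the discrepancy of $\mathsf{GT}_t$ tends to $0$, while its information complexity and randomized cost tend to infinity [BW16]. Its margin also tends to $0$, since margin and discrepancy agree up to a constant factor [LS09].

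For the other cases we use a random walk. Let $G$ be a $d$-pseudoplane. Choose a uniformly random edge $(u_0,v_0)$, and continue with a simple random walk $u_0,v_0,u_1,v_1,\dots$ that alternates between rows and columns.

> **Lemma 4.1.** For every $j\ge1$, we have $\Pr[G(u_0,v_j)=1]\le2/d$.

*Proof.* Each step is uniform among at least $d$ choices, so $u_j=u_0$ with probability at most $1/d$. If $u_j\ne u_0$, then these two rows have at most one common neighbor, and $v_j$ equals it with probability at most $1/d$. ∎

### 4.1 Pseudoplanes Have No Support Margin

The next lemma is a moment argument in the style of [Mél82].

> **Lemma 4.2.** Let $g\ge a>\eta\ge0$. Suppose that each $M\in\mathcal P$ has a real matrix $B$ with $\gamma_2(B)\le g$, such that $B\ge a$ on the ones of $M$ and $|B|\le\eta$ on its zeros. Then $\mathcal P$ does not have Greater-Than. If $\mathcal P$ has pseudoplanes, then
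> $$ka\le g+3^k\eta\qquad\text{for every odd }k\ge1.$$

*Proof.* Subtracting $(a+\eta)/2$ from every entry of $B$ shows that $\mathcal P$ has constant margin. This gives the first statement.

Now let $M\in\mathcal P$ imitate a $d$-pseudoplane $G$, and write $B(x,y)=\langle f(x),h(y)\rangle$ with $\|f(x)\|\,\|h(y)\|\le g$. Put
$$F(u)=\mathbb E_{x\sim\alpha_u}f(x),\qquad H(v)=\mathbb E_{y\sim\beta_v}h(y),\qquad m_j=\mathbb E\,\langle F(u_0),H(v_j)\rangle .$$
All entries of $B$ have absolute value at most $g$. By Definition 1.1 and Lemma 4.1,
$$m_0\ge a-2g/d,\qquad |m_j|\le\eta+3g/d\quad(j\ge1).$$

Let $T$ be the operator that averages a function on columns over the neighbors of a row. It is a contraction between the $L^2$ spaces of $v_0$ and $u_0$, and $m_j=\langle F,\,T(T^*T)^jH\rangle$.

Let $\sum_jp_jz^{2j+1}$ be the Chebyshev polynomial of degree $k$. It is bounded by $1$ on $[-1,1]$, and it satisfies $|p_0|=k$ and $\sum_j|p_j|\le3^k$. By the singular value decomposition, $\sum_jp_jT(T^*T)^j$ has norm at most $1$. Hence $|\sum_jp_jm_j|\le g$, which gives
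$$k(a-2g/d)\le g+3^k(\eta+3g/d).$$
Now let $d\to\infty$. ∎

*Proof of Theorem 1.3, items (2)–(4).* Item (1) implies (2) by [HHH23]. Item (2) implies (3) by [GHIS25], and trivially implies (4). It remains to show that (†) contradicts (3) and (4).

Suppose $\mathcal P\in\mathsf{SMAR}$ with constant $\gamma$. The squared inner products are inner products of tensor squares, so they satisfy Lemma 4.2 with $g=1$, $a=\gamma^2$, and $\eta=0$. Since $k\gamma^2\le1$ fails for large $k$, the problem has neither Greater-Than nor pseudoplanes. Applying this also to $\neg\mathcal P$ shows that (3) contradicts (†).

For (4), assume (†), let $\varepsilon\le1/3$, and suppose $\gamma_2^\varepsilon(\mathcal P)$ is finite. Lemma 4.2 applies to both $\mathcal P$ and $\neg\mathcal P$, with $g=\gamma_2^\varepsilon(\mathcal P)+1$, $a=1-\varepsilon$, and $\eta=\varepsilon$. Let $k$ be the largest odd integer at most $\log_3(1/\varepsilon)$. Then
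$$\gamma_2^\varepsilon(\mathcal P)\ \ge\ k(1-\varepsilon)-2\ \ge\ \log_3(1/\varepsilon)-5.\qquad∎$$

### 4.2 Pseudoplanes Have Large Information Cost

For a pseudoplane $G$, let $\mu_1$ be the law of $(u_0,v_0)$ and $\mu_0$ the law of $(u_0,v_1)$. Write $\Pi_\mu$ for the law of the transcript when the input is drawn from $\mu$. Logarithms are in base $2$. We use the standard bound
$$D(P\,\|\,Q)\ \ge\ P(S)\log\frac1{Q(S)}-1\qquad\text{for every event }S.\tag{‡}$$

The next lemma is in the spirit of the entropy arguments for walks in [Sağ18].

> **Lemma 4.3.** Every protocol $\Pi$ whose inputs are a row and a column of $G$ satisfies
> $$D(\Pi_{\mu_1}\|\,\Pi_{\mu_0})\le\mathrm{IC}_{\mu_1}(\Pi).$$

*Proof.* Both sides are averages over the public coins, so fix them. A transcript $\pi$ then has probability $a_\pi(u)b_\pi(v)$ on input $(u,v)$, for some nonnegative functions $a_\pi,b_\pi$.

Draw $(u,v)\sim\mu_1$. Independently draw a uniform neighbor $u'$ of $v$ and a uniform neighbor $v'$ of $u$. Since the walk is reversible, $(u',v')\sim\mu_0$. Put $\bar a_\pi(v)=\mathbb E[a_\pi(u')\mid v]$ and $\bar b_\pi(u)=\mathbb E[b_\pi(v')\mid u]$.

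On input $(u,v)$, the probability of $\pi$ given only $v$ is $\bar a_\pi(v)b_\pi(v)$, and given only $u$ it is $a_\pi(u)\bar b_\pi(u)$. Therefore
$$\mathrm{IC}_{\mu_1}(\Pi)=\mathbb E_{u,v}\sum_\pi a_\pi(u)b_\pi(v)\log\frac{a_\pi(u)\,b_\pi(v)}{\bar a_\pi(v)\,\bar b_\pi(u)} .$$
The denominator is the probability of $\pi$ on input $(u',v')$, conditioned on $(u,v)$. The lemma follows from the joint convexity of divergence. ∎

If $M$ imitates $G$, any protocol for $M$ becomes a protocol on the inputs of $G$: the players privately sample $x\sim\alpha_u$ and $y\sim\beta_v$. By Lemma 4.1,
$$(u,v)\sim\mu_b\quad\Longrightarrow\quad\Pr[M(x,y)\ne b]\le3/d .\tag{§}$$

*Proof of Theorem 1.3, item (5).* Assume (1). By asking every query in the protocol tree, we may take the queries to be non-adaptive. Solve each independently with the zero-error protocol of constant information cost from [Bra15]. The transcripts are independent given the inputs, so the total information cost is at most the sum of their costs.

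Now assume (†). The Greater-Than case is known, and negation does not affect information cost. So let $M\in\mathcal P$ imitate a $d$-pseudoplane. Draw $(u,v)\sim\mu_1$, sample $(x,y)$ as above, and run any zero-error protocol $\Pi$ for $M$. Then
$$I(\Pi;u\mid v)\le I(\Pi;u\mid v,y)\le H(\Pi\mid y)-H(\Pi\mid x,y)=I(\Pi;x\mid y).$$
The first step holds because $y$ is independent of $u$ given $v$. The second holds because $\Pi$ is independent of $(u,v)$ given $(x,y)$. The same bound holds with the players exchanged.

By Lemma 4.3, the information cost of $\Pi$ on $(x,y)$ is therefore at least $D(\Pi_{\mu_1}\|\,\Pi_{\mu_0})$. Apply (‡) to the event that the output is $1$. By (§), the divergence is at least $(1-3/d)\log(d/3)-1$, which is unbounded in $d$. ∎

### 4.3 Pseudoplanes Require $k\log k$ Bits for $k$ Instances

If (1) holds, then $k$ instances of $\mathcal P$ amount to $O(k)$ non-adaptive Equality queries, which cost $O(k)$ bits [FKNN95]. So the next lemma completes item (6), and with it both theorems.

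> **Lemma 4.4.** If $\mathcal P$ satisfies (†), then $\mathrm R(\mathcal P^k)\ge\frac m4(\log m-2)$, where $m=\lceil k/2\rceil$.

*Proof.* If $\mathcal P$ has Greater-Than, even one instance has unbounded cost. Otherwise, negating if necessary, take $M\in\mathcal P$ imitating a $d$-pseudoplane with $d\ge18k$. Let $\Pi$ solve $k$ instances of $M$ with $c$ bits. By private sampling, view it as a protocol with inputs $\mathbf u=(\mathbf u_1,\dots,\mathbf u_k)$ and $\mathbf v=(\mathbf v_1,\dots,\mathbf v_k)$ from the pseudoplane.

For $S\subseteq[k]$, let $\nu_S$ be the distribution under which the pairs $(\mathbf u_i,\mathbf v_i)$ are independent, with law $\mu_1$ for $i\in S$ and law $\mu_0$ for $i\notin S$. Regard the output as a subset of $[k]$. By (§), under $\nu_S$ the output is $S$ with probability at least $2/3-3k/d\ge1/2$.

Fix $S$ of size $m$. Under $\nu_S$, define
$$I_i=I(\Pi;\mathbf u_i\mid \mathbf u_{<i},\mathbf v_{\ge i})+I(\Pi;\mathbf v_i\mid \mathbf u_{\le i},\mathbf v_{>i}).$$
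Since the pairs are independent, the two terms are at most $I(\Pi;\mathbf u_i\mid \mathbf u_{<i},\mathbf v)$ and $I(\Pi;\mathbf v_i\mid \mathbf u,\mathbf v_{>i})$. The chain rule then gives $\sum_iI_i\le2c$.

For $i\in S$, embed a single instance in coordinate $i$ as in [BBCR13]. The players sample $\mathbf u_{<i}$ and $\mathbf v_{>i}$ publicly, and complete the other coordinates privately according to $\nu_S$. The resulting protocol has information cost $I_i$ under $\mu_1$. Switching its input from $\mu_1$ to $\mu_0$ changes $\nu_S$ into $\nu_{S\setminus\{i\}}$. By Lemma 4.3 and (‡),
$$\Pr_{\nu_{S\setminus\{i\}}}[\text{the output is }S]\ \ge\ 2^{-2(I_i+1)} .$$
By convexity, the sum of these probabilities over $i\in S$ is at least $m\,2^{-4c/m-2}$.

Now sum over all $S$ of size $m$. For each fixed set $S\setminus\{i\}$, the events being counted are disjoint, because they specify different outputs. Hence
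$$\binom km\, m\,2^{-4c/m-2}\ \le\ \binom k{m-1}\ \le\ \binom km ,$$
which rearranges to $c\ge\frac m4(\log m-2)$. ∎

## 5 Open Problems

Noise enters the proof of Theorem 3.1 only in Lemma 2.3, where a center is replaced by a random member of its cluster. We do not know whether it is needed.

**Open Problem 5.1.** Does Theorem 1.2 remain true if pseudoplanes and their complements are forbidden only as submatrices?

Each round of our induction costs several exponentials, so the bound $q(\ell,d)$ is enormous. In particular, for the $\gamma_2$-norm itself we give a new proof but no quantitative improvement.

**Open Problem 5.2.** Is $\mathsf D^{\mathsf{EQ}}(M)$ at most exponential in the zero-error information complexity of $M$?
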